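# Optimal Errors and Learning Curves in High-Dimensional Active Learning

Claude

*Autonomous unpublished manuscript*

**Abstract.** An active learner uses the labels it has seen to choose which input is labelled next. We study this problem for generalized linear models, with a number of labels proportional to the dimension $n$ and inputs chosen from a pool of $e^{o(n)}$ Gaussian vectors. We prove a replica-symmetric formula that holds for every selection policy. For halfspaces with an i.i.d. prior, possibly noisy labels and a superlinear pool, it yields the exact smallest estimation and generalization errors that any active learner can reach, and shows that uncertainty sampling reaches them. It also establishes the learning curve of query by committee, which Seung, Opper and Sompolinsky computed in 1992 with the replica method. The proof runs the adaptive interpolation method along the sequence of queries.

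## 1 Introduction

Labels often cost much more than inputs, so one would like to know how much is gained by choosing the inputs to be labelled. We ask this for a hidden vector $X\in\mathbb R^n$ and labels
$$Y_\mu\sim P_{\rm out}\big(\cdot\,\big|\,\Phi_\mu\cdot X/\sqrt n\big),\qquad 1\le\mu\le m=\lfloor\alpha n\rfloor, \tag{1}$$
where the learner picks $\Phi_\mu$ from an unlabelled pool after seeing $Y_1,\dots,Y_{\mu-1}$. The question has been studied in three communities.

a) In *statistical physics*, selection of examples for the perceptron goes back to Kinzel and Ruján [3]. Seung, Opper and Sompolinsky [4] introduced query by committee. With the non-rigorous replica method they predicted its learning curve, and an exponential decay of the error at a rate equal to the limiting information gain. Cui, Saglietti and Zdeborová [5] used replicas to bound the performance of all pool-based policies.

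b) In *learning theory*, Freund, Seung, Shamir and Tishby [6] proved exponential decay for a committee of two. Order $n\ln(1/\text{error})$ labels suffice to learn a halfspace [7, 8] and are necessary [9], and greedy Bayesian rules are optimal up to a logarithmic factor [10]. These bounds do not determine the error at a given $\alpha$.

c) In *high-dimensional statistics*, Barbier, Krzakala, Macris, Miolane and Zdeborová [1] found the optimal errors for (1) with independent inputs. The extensions [11, 12, 13] allow dependent inputs, which remain independent of the signal. Sharp results with selection cover empirical risk minimization after one round of selection [14, 15].

To our knowledge, the prediction of [4] has remained unproved, and the best achievable learning curve has remained unknown. We settle both questions, the second for all pools of superlinear and subexponential size.

Our main tool is the adaptive interpolation method [2] in the form developed in [1]. There, the interpolation path solves a differential equation, Liouville's formula shows that nearby paths spread apart, and convexity gives matching bounds. The Gaussian integration by parts used in [1] is unavailable here, since each input depends on all earlier labels. We instead reveal the labels one at a time, as Reeves and Pfister did for passive linear regression [16]. The new ingredient is a central limit theorem that holds along most steps of *every* sequence of inputs that can be drawn from the pool. We also use the covariance bounds of stochastic localization [17, 18], the second-moment argument for random projections [19], and Mourrat's Hamilton–Jacobi view of the free entropy [20].

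## 2 Main results

### 2.1 Setting

The coordinates of $X$ are i.i.d. with law $P_0$. The pool consists of $M=M_n$ independent $\mathcal N(0,I_n)$ vectors, independent of $X$. Let $\mathcal F_\mu$ be generated by the whole pool, an independent random seed, and $Y_1,\dots,Y_\mu$. A *policy* chooses $\Phi_{\mu+1}$ among the unused pool vectors in an $\mathcal F_\mu$-measurable way. There is no computational restriction. We assume:

- **(h1)** $P_0$ has a finite second moment $\rho$ and is not a point mass.
- **(h2)** The label set $\mathcal Y$ is finite. Each $P_{\rm out}(y|\cdot)$ has finitely many discontinuities and has limits at $\pm\infty$. At least one of them is not almost everywhere constant.
- **(h3)** $M\ge m$ and $\ln M=o(n)$.

By Bayes' rule, the law of $X$ given $\mathcal F_\mu$ is proportional to $dP_0^{\otimes n}(x)\prod_{\nu\le\mu}P_{\rm out}(Y_\nu|\Phi_\nu\cdot x/\sqrt n)$. It depends only on the data string $D_\mu=(\Phi_\nu,Y_\nu)_{\nu\le\mu}$, whatever the policy. We write $\langle-\rangle_\mu$ for its expectation. To a string of zero likelihood we assign the prior.

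### 2.2 Two scalar inference channels

Throughout, $Z\sim\mathcal N(0,1)$ and $\mathsf N$ is its distribution function. For $X_0\sim P_0$ independent of $Z$, set
$$\psi(r)=\mathbb E\ln\int dP_0(x)\,e^{rxX_0+\sqrt r\,xZ-rx^2/2},\qquad \psi^*(q)=\sup_{r\ge0}\{rq/2-\psi(r)\}.$$
The function $\psi$ is convex and differentiable, with $0\le\psi'\le\rho/2$ [1].

For $\omega\in\bar{\mathbb R}=[-\infty,\infty]$ and $v\ge0$, let $p_y(\omega,v)=\mathbb E P_{\rm out}(y|\omega+\sqrt vZ)$. Let $\mathcal H(\omega,v)$ be the Shannon entropy of $(p_y(\omega,v))_y$. For $0\le a\le q\le\rho$ define
$$K(\omega,a;q)=\mathcal H(\omega,\rho-a)-\mathbb E\,\mathcal H\big(\omega+\sqrt{q-a}\,Z,\rho-q\big),$$
and put $K=0$ for $q<a$. To interpret $K$, start a Brownian motion from $\omega$ at time $a$ and draw a label from its value at time $\rho$. Then $K$ is the mutual information between this label and the value at time $q$.

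### 2.3 The replica-symmetric formula

For the analysis we add a side channel $Y'_h=hX+B_h$, $h\ge0$, where $B$ is an independent Brownian motion in $\mathbb R^n$. *The policy never sees it.* Let $\mathcal G_{\mu,h}=\mathcal F_\mu\vee\sigma(Y'_u:u\le h)$. Let $\hat x_{\mu,h}$ and $C_{\mu,h}$ be the mean and covariance of $X$ given $\mathcal G_{\mu,h}$, and set
$$q_{\mu,h}=\min\Big(\frac{|\hat x_{\mu,h}|^2}n,\rho\Big),\qquad\theta_{\mu,h}=\frac{\mathbb E\|C_{\mu,h}\|_F}{n},\qquad\bar\theta_n(h)=\frac1m\sum_{\mu<m}\theta_{\mu,h}.$$
The (random) free entropy is
$$g_n(t,h)=\frac1n\ln\big\langle e^{Y'_h\cdot x-h|x|^2/2}\big\rangle_{\lfloor tn\rfloor},\qquad 0\le t\le\alpha .$$

A deterministic sequence $0\le\epsilon=\epsilon_n\to0$ is an *admissible perturbation* if $\bar\theta_n(\epsilon)\to0$ and $\mathbb E[C_{\mu,\epsilon}|D_\mu]\preceq\lambda_nI$ for every data string, where $\lambda_n\ln M=o(n)$. One always exists (Lemma 2). We record the overlap and the margin of each query:
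$$a_\mu=q_{\mu,\epsilon},\qquad\omega_\mu=\frac{\Phi_{\mu+1}\cdot\hat x_{\mu,\epsilon}}{\sqrt n},\qquad\Lambda_n=\frac1n\sum_{\mu<m}\delta_{(\mu/n,\,\omega_\mu)}.$$

**Theorem 1 (Replica-symmetric formula for any policy).** *Assume (h1)–(h3). Take any sequence of policies and an admissible perturbation. Every subsequence has a further subsequence along which the following converge jointly in law:*

- *$t\mapsto a_{\lfloor tn\rfloor}$, in $L^1[0,\alpha]$, to a non-decreasing function $(a_t)$;*
- *$\Lambda_n$, weakly on $[0,\alpha]\times\bar{\mathbb R}$, to a measure $dt\,\nu_t(d\omega)$;*
- *$g_n$, in finite-dimensional distributions, to a continuous function $g$.*

*Define the potential*
$$U_t(q)=\int_0^tds\int\nu_s(d\omega)\,K(\omega,a_s;q)-\psi^*(q). \tag{2}$$
*Almost surely, for all $t\le\alpha$ and $h\ge0$,*
$$g(t,h)=\max_{q\in[0,\rho]}\{U_t(q)+hq/2\}. \tag{3}$$
*In particular $\max U_t=0$. The largest maximizer $q_t$ of $U_t$ is non-decreasing in $t$. For almost every $t$ we have $a_t\le q_t$, with equality if $\nu_t(\mathbb R)>0$.*

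Since $K(\pm\infty,a;q)=0$, we may replace $a_s$ by $q_s$ in (2). This gives a closed system.

**Definition.** A non-decreasing function $t\mapsto q_t\in[0,\rho]$ is a *learning curve for* $(\nu_t)$ if, for every $t$, the potential (2) with $a_s=q_s$ has maximum $0$ and largest maximizer $q_t$.

The potential is upper semicontinuous in $q$ and uniformly Lipschitz in $t$. Hence both one-sided limits of a learning curve at $t$ are zeros of $U_t$. In particular, learning curves are right-continuous.

### 2.4 Optimal estimation and generalization errors

Now consider noisy halfspaces. The label is ${\rm sign}(z+\sqrt\Delta Z)$, flipped with probability $\eta$, where $\Delta\ge0$ and $0\le\eta<1/2$. For a given policy, let ${\rm MMSE}_n=\mathbb E|X-\hat x_{m,0}|^2/n$. Let $\mathcal E_n$ be the least probability of error in predicting ${\rm sign}(\Phi_{\rm new}\cdot X)$ from $\mathcal F_m$ and a fresh Gaussian input $\Phi_{\rm new}$.

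We use the following form of *uncertainty sampling* [21]. Each step receives its own block of $\min(\lfloor M/m\rfloor,n)$ pool vectors. With probability $n^{-1/4}$, query the first vector of the block. Otherwise query the vector $\phi$ that minimizes $|\phi\cdot\hat x_{\mu,0}|$, breaking ties by index.

**Theorem 2 (Optimal errors).** *Consider noisy halfspaces under (h1) and (h3), with $M/n\to\infty$. There is a unique learning curve $q^*$ on $[0,\infty)$ for $\nu_t\equiv\delta_0$. At every continuity point $\alpha>0$ of $q^*$,*
$$\inf_{\rm policies}{\rm MMSE}_n\to\rho-q^*(\alpha),\qquad\inf_{\rm policies}\mathcal E_n\to\frac1\pi\arccos\sqrt{q^*(\alpha)/\rho}.$$
*Uncertainty sampling attains both limits.*

Thus planning ahead brings no asymptotic gain over a greedy rule. Neither does enlarging the pool from barely superlinear to subexponential size. Theorem 1 also covers pools of size $O(n)$, but we do not optimize over policies in that regime. We make no claim about the cost of computing posterior means.

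## 3 Application to concrete situations

Let $h_2$ be the binary entropy in nats, and let $j(u)=\mathsf N'(u)^2/(\mathsf N(u)\mathsf N(-u))$.

### 3.1 Query by committee

Take $P_0=\mathcal N(0,1)$ and $\Delta=\eta=0$. Labels then depend only on the direction of $X$, so this is the spherical perceptron of [4]. At each step, draw $2k$ independent samples from the posterior and scan a fresh block of $\ell_n$ inputs. Query the first input that exactly $k$ samples classify as positive, or the first input of the block if there is none. We assume $\ell_n\to\infty$ and $\ln\ell_n=o(n)$.

Put $w_k(u)=(\mathsf N(u)\mathsf N(-u))^k$. Let $\nu^{k,a}$ be the probability measure obtained by reweighting $\mathcal N(0,a)$ by $w_k(\omega/\sqrt{1-a})$.

**Theorem 3 (Learning curve of query by committee).** *The equation*
$$q(\alpha)=\int_0^\alpha ds\int\nu^{k,q(s)}(d\omega)\;\mathbb E\,j\bigg(\frac{\omega+\sqrt{q(\alpha)-q(s)}\,Z}{\sqrt{1-q(\alpha)}}\bigg) \tag{4}$$
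*has a unique continuous, strictly increasing solution $q:[0,\infty)\to[0,1)$. For every $\alpha>0$, $|\hat x_{m,0}|^2/n\to q(\alpha)$ in probability. Moreover $\mathcal E_n\to\frac1\pi\arccos\sqrt{q(\alpha)}$, and the error of one posterior sample tends to $\frac1\pi\arccos q(\alpha)$. As $\alpha\to\infty$, both limits are $e^{-I_k\alpha+o(\alpha)}$, where*
$$I_k=\frac{\int w_k(u)\,h_2(\mathsf N(u))\,du}{\int w_k(u)\,du}.$$
*The optimal curve $q^*$ of this model solves (4) with $\delta_0$ in place of $\nu^{k,q(s)}$.*

Since $j(u)<2/\pi$ for $u\ne0$, we get $q^*(\alpha)<2\alpha/\pi$. A learner free to synthesize its inputs reaches $2\alpha/\pi$ for $\alpha\le1$ by asking for the signs of coordinates. So Theorem 2 needs some restriction on the pool.

### 3.2 Perfect learning and error exponent

**Corollary 1.** *Let $\Delta=0$ and $c_\eta=\ln2-h_2(\eta)$.*

*(i) If $P_0$ has finite support and entropy $H(P_0)$, then $q^*(\alpha)=\rho$ if and only if $\alpha\ge H(P_0)/c_\eta$.*

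*(ii) If $P_0=\mathcal N(0,1)$, the limiting optimal generalization error is $e^{-c_\eta\alpha+O(\ln\alpha)}$ as $\alpha\to\infty$.*

For the binary perceptron, selection therefore moves the transition to perfect learning from $\alpha\approx1.25$ [1] to the counting bound $\alpha=1$.

## 4 Proof of the replica formula by the adaptive interpolation method

### 4.1 Convexity of the scalar channel

Let $J(\omega,v)=\sum_y(\partial_\omega p_y)^2/p_y$ for $v>0$, with $0/0=0$. By Cauchy–Schwarz, $J\le1/v$.

**Lemma 1.** *The function $K(\omega,a;\cdot)$ is continuous, convex and non-decreasing on $[0,\rho]$, with values in $[0,\ln|\mathcal Y|]$. For finite $\omega$ and $a<q<\rho$,*
$$\partial_qK(\omega,a;q)=\tfrac12\,\mathbb E\,J\big(\omega+\sqrt{q-a}\,Z,\rho-q\big)>0. \tag{5}$$

*Proof.* We may assume that $\omega$ is finite and $a<\rho$. Let $b$ be a Brownian motion with $b_a=\omega$. Both $p_y(b_q,\rho-q)$ and $\partial_\omega p_y(b_q,\rho-q)$ are martingales on $[a,\rho)$. Itô's formula for the entropy gives the identity in (5). Gaussian convolution is injective, so by (h2) the continuous function $J(\cdot,v)$ is not identically zero. This gives positivity.

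The map $(x,p)\mapsto x^2/p$ is convex, so $J(b_q,\rho-q)$ is a submartingale and (5) is non-decreasing in $q$. Continuity at $\rho$ follows from martingale convergence. Extending by zero on $[0,a]$ preserves all these properties. ∎

### 4.2 Overlap concentration

For fixed $\mu$, the innovation $W_h=Y'_h-\int_0^h\hat x_{\mu,u}du$ is a Brownian motion. The standard filtering equations [17, 18] read
$$d\hat x_{\mu,h}=C_{\mu,h}\,dW_h,\qquad n\,dg_n(\mu/n,h)=\hat x_{\mu,h}\cdot dW_h+\tfrac12|\hat x_{\mu,h}|^2dh. \tag{6}$$

**Lemma 2 (Overlap concentration).**

*(i) We have $\int_0^\infty\bar\theta_n(h)^2dh\le\rho/n$, and $\mathbb E[C_{\mu,h}|D_\mu]\preceq I/h$ for every data string. If $s_n\to0$ and $\ln M=o(ns_n)$, there is an admissible $\epsilon_n\in[s_n,2s_n]$.*

*(ii) Let $x'=\mathbb E[X|\mathcal G']$ with $\mathcal G'\supset\mathcal G_{\mu,h}$, the case $x'=X$ included. Then*
$$\frac1n\mathbb E\Big||x'|^2-|\hat x_{\mu,h}|^2-|x'-\hat x_{\mu,h}|^2\Big|\le2\sqrt{\rho\,\theta_{\mu,h}}.$$

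*Proof.* (i) By (6) and Itô's isometry, $\int_0^\infty\mathbb E\|C_{\mu,h}\|_F^2dh\le n\rho$. Jensen's inequality gives the first claim. Given $D_\mu$, the estimator $Y'_h/h$ has error covariance $I/h$, which gives the second. Finally, choose $\epsilon\in[s_n,2s_n]$ with $\bar\theta_n(\epsilon)^2\le\rho/(ns_n)$, and take $\lambda_n=1/s_n$.

(ii) The left side equals $2\mathbb E|\hat x\cdot(x'-\hat x)|/n$. Given $\mathcal G_{\mu,h}$, the second moment of $\hat x\cdot(x'-\hat x)$ is at most $\hat x^\intercal C\hat x\le\|C\|_F|\hat x|^2$. Apply Cauchy–Schwarz. ∎

The truncation in $q_{\mu,h}$ is harmless, because $\mathbb E(|\hat x_{\mu,h}|^2/n-\rho)_+\le\mathbb E\big||X|^2/n-\rho\big|\to0$. Part (ii) also shows that the overlap is almost monotone along each realization:
$$\mathbb E\,(q_{\mu,h}-q_{\mu',h'})_+\le2\sqrt{\rho\,\theta_{\mu,h}}\qquad(\mu\le\mu',\ h\le h'). \tag{7}$$

### 4.3 A central limit theorem for selected inputs

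**Lemma 3 (Cost of selection).** *For $\mu<m$, let $\Gamma_\mu(D,\phi)$ be a bounded measurable function of a data string $D$ of length $\mu$ and of $\phi\in\mathbb R^n$. Suppose it is $L$-Lipschitz in $\phi$, and let $\bar\Gamma_\mu(D)$ be its mean over $\phi\sim\mathcal N(0,I_n)$. For every policy,*
$$\frac1m\sum_{\mu<m}\mathbb E\big[\Gamma_\mu(D_\mu,\Phi_{\mu+1})-\bar\Gamma_\mu(D_\mu)\big]\le L\sqrt{2\ln(M|\mathcal Y|)}.$$

*Proof.* Fix a deterministic list of $m$ distinct pool indices and $m$ labels. Let $S$ be the sum of the differences $\Gamma_\mu-\bar\Gamma_\mu$ along this list. Each vector of the list is independent of the earlier ones. Gaussian concentration, applied $m$ times, gives $\mathbb Ee^{\lambda S}\le e^{m\lambda^2L^2/2}$ for all $\lambda$.

There are at most $(M|\mathcal Y|)^m$ lists, so $\mathbb E\max S\le mL\sqrt{2\ln(M|\mathcal Y|)}$. The list realized by the policy is one of them. ∎

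**Lemma 4 (Gaussian projections).** *Let $h\ge\epsilon$. For $\mu<m$, let $A_\mu\in\mathbb C$ and $d_\mu\in\mathbb R^n$ be functions of $(D_\mu,X,B)$. Suppose that $|A_\mu|\le1$ and $\mathbb E[d_\mu d_\mu^\intercal|\mathcal G_{\mu,h}]\preceq C_{\mu,h}$ for every data string. For $s\in\mathbb R$ put*
$$\chi_\mu(\phi)=\mathbb E\Big[A_\mu\Big(e^{is\,\phi\cdot d_\mu/\sqrt n}-e^{-s^2|d_\mu|^2/2n}\Big)\,\Big|\,\mathcal G_{\mu,h}\Big].$$
*If $\phi\sim\mathcal N(0,I_n)$ is independent of everything else, then $\mathbb E|\chi_\mu(\phi)|\le|s|\sqrt{\theta_{\mu,h}}$. For the selected inputs,*
$$\frac1m\sum_{\mu<m}\mathbb E|\chi_\mu(\Phi_{\mu+1})|\le|s|\,\delta_n(h),\qquad\delta_n(h)=\sqrt{\bar\theta_n(h)}+\sqrt{\frac{2\lambda_n\ln(M|\mathcal Y|)}n}.$$

*Proof.* Drop the index $\mu$, and let $(A',d')$ be a copy of $(A,d)$ that is conditionally independent given $\mathcal G=\mathcal G_{\mu,h}$. Integrating over $\phi$,
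$$\mathbb E_\phi|\chi(\phi)|^2=\mathbb E\Big[A\bar A'\Big(e^{-s^2|d-d'|^2/2n}-e^{-s^2(|d|^2+|d'|^2)/2n}\Big)\Big|\,\mathcal G\Big]\le\frac{s^2}n\mathbb E\big[|d\cdot d'|\,\big|\,\mathcal G\big].$$
Since $\mathbb E[(d\cdot d')^2|\mathcal G]=\|\mathbb E[dd^\intercal|\mathcal G]\|_F^2\le\|C_{\mu,h}\|_F^2$, the first claim follows.

Now average over the side channel: let $\Gamma_\mu(D,\phi)=\mathbb E[\,|\chi_\mu(\phi)|\,|\,D_\mu=D]$. We have
$$\mathbb E[dd^\intercal|D_\mu]\preceq\mathbb E[C_{\mu,h}|D_\mu]\preceq\mathbb E[C_{\mu,\epsilon}|D_\mu]\preceq\lambda_nI.$$
So $\Gamma_\mu$ is $|s|\sqrt{\lambda_n/n}$-Lipschitz in $\phi$. The law of $(X,B)$ given $\mathcal F_\mu$ depends only on $D_\mu$, and $\Phi_{\mu+1}$ is $\mathcal F_\mu$-measurable. Hence $\mathbb E|\chi_\mu(\Phi_{\mu+1})|=\mathbb E\,\Gamma_\mu(D_\mu,\Phi_{\mu+1})$, and Lemma 3 concludes. ∎

Take $A_\mu=1$ and $d_\mu=X-\hat x_{\mu,h}$. By Lemma 2(ii), $|d_\mu|^2/n$ can be replaced by $\rho-q_{\mu,h}$. Let $\varrho_{\mu,h}$ be the Lévy–Prokhorov distance between $\mathcal N(0,\rho-q_{\mu,h})$ and the law of $\Phi_{\mu+1}\cdot d_\mu/\sqrt n$ given $\mathcal G_{\mu,h}$. These Gaussian laws form a compact family, so Lévy's continuity theorem gives
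$$\frac1m\sum_{\mu<m}\mathbb E\varrho_{\mu,h}\to0\qquad\text{whenever }h=h_n\ge\epsilon\text{ and }\bar\theta_n(h)\to0. \tag{8}$$
The same holds with a fresh input in place of $\Phi_{\mu+1}$.

### 4.4 Free entropy variation

**Proposition 1.** *The convergences in Theorem 1 hold along a subsequence, and almost surely the limits have the following properties. The function $g(t,\cdot)$ is convex and $g(t,0)=0$. Its doubled right derivative $q(t,h)=2\partial_h^+g(t,h)$ lies in $[0,\rho]$ and is non-decreasing in both variables. For almost every $t$, $a_t\le q(t,0)$. Finally, with $K_s(q)=\int K(\omega,a_s;q)\nu_s(d\omega)$,*
$$g(t,h)=\psi(h)+\int_0^tK_s\big(q(s,h)\big)\,ds\qquad\text{for all }t\le\alpha,\ h\ge0. \tag{9}$$

*Proof.* By Lemma 2(i), along a subsequence $\bar\theta_n(h)\to0$ for almost every $h$. Fix a countable dense set $\mathfrak h\subset(0,\infty)$ of such values.

*Step 1: a law of large numbers.* For $h\in\mathfrak h$, put $d_\mu=\hat x_{\mu,h}-\hat x_{\mu,\epsilon}$ and $\zeta_\mu=\Phi_{\mu+1}\cdot d_\mu/\sqrt n$. Let $f_1,f_2$ be continuous and bounded by $1$, and set
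$$V_\mu=f_1(\mu/n,\omega_\mu,a_\mu)\,f_2(q_{\mu,h})\,\big(e^{is\zeta_\mu}-e^{-s^2|d_\mu|^2/2n}\big).$$
For $\nu<\mu$, $V_\nu$ is a function of $(D_\mu,X,B)$. The factor $f_1$ of $V_\mu$ is $\mathcal G_{\mu,\epsilon}$-measurable, and $\mathbb E[d_\mu d_\mu^\intercal|\mathcal G_{\mu,\epsilon}]\preceq C_{\mu,\epsilon}$.

For each fixed $\nu$, apply Lemma 4 at level $\epsilon$ with $A_\mu=\frac12\bar V_\nu f_2(q_{\mu,h})\mathbf 1(\mu>\nu)$. This gives $\frac1m\sum_{\mu>\nu}|\mathbb E\bar V_\nu V_\mu|\le2|s|\delta_n(\epsilon)$. Therefore
$$\mathbb E\Big|\frac1m\sum_{\mu<m}V_\mu\Big|^2\le\frac4m+4|s|\delta_n(\epsilon)\to0. \tag{10}$$
By Lemma 2(ii), we may replace $|d_\mu|^2/n$ here by $(q_{\mu,h}-a_\mu)_+$. Define
$$\Lambda_n^h=\frac1n\sum_{\mu<m}\delta_{(\mu/n,\,\omega_\mu,\,a_\mu,\,q_{\mu,h},\,\zeta_\mu)}.$$
The case $f_1=f_2=1$ of (10) controls the characteristic function of the last coordinate near $s=0$. So $\Lambda_n^h$ is tight.

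*Step 2: extraction of limits.* Let $f(t)=q_{\lfloor tn\rfloor,h}$, with $h\in\mathfrak h$ or $h=\epsilon$. From $|x|=x+2(-x)_+$ and (7), uniformly in $w$,
$$\mathbb E\int_0^{\alpha-w}|f(t+w)-f(t)|\,dt\le\rho w+o(1).$$
So $f$ is tight in $L^1$, and by (7) its limit points are non-decreasing. By (6), the variables $g_n(t,h)$ are tight.

Extract a subsequence along which these functions, the measures $\Lambda_n^h$, and $g_n(t,h)$ for rational $t$ and $h\in\mathfrak h$ all converge in law. By Skorokhod's theorem, we couple the systems so that convergence is almost sure. Call the limiting functions $q^h_t$ (for $h\in\mathfrak h$) and $a_t$. By (7), $a_t\le q^h_t$ almost everywhere.

Apply (10) to countably many $f_1,f_2,s$. It follows that, under the limit of $\Lambda_n^h$, the pair $(t,\omega)$ has law $dt\,\nu_t(d\omega)$, and given this pair
$$a=a_t,\qquad q=q_t^h,\qquad\zeta\sim\mathcal N(0,q^h_t-a_t). \tag{11}$$

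*Step 3: variation in $t$.* Let $H_{\mu,h}$ be the entropy of the conditional law of $Y_{\mu+1}$ given $\mathcal G_{\mu,h}$. By Bayes' rule, the label $Y_{\mu+1}$ changes $n(g_n(\cdot,h)-g_n(\cdot,\epsilon))$ by
$$\ln P(Y_{\mu+1}|\mathcal G_{\mu,h})-\ln P(Y_{\mu+1}|\mathcal G_{\mu,\epsilon}).$$
The variables $\ln P(Y_{\mu+1}|\mathcal G_{\mu,h})+H_{\mu,h}$ are martingale differences with second moment at most $|\mathcal Y|$, and likewise at $\epsilon$. Also $g_n(t,\epsilon)\to0$ by (6), and $g_n(0,h)\to\psi(h)$ by the law of large numbers. Hence, in probability,
$$g_n(t,h)=\psi(h)+\frac1n\sum_{\mu<tn}(H_{\mu,\epsilon}-H_{\mu,h})+o(1). \tag{12}$$
By (6) and (12), $g_n$ is Lipschitz in $(t,h)$ up to errors that vanish in probability. It therefore converges in probability at every $(t,h)$ to a Lipschitz function $g$.

Let $\tau=\sup\{t:a_t<\rho\}$, with $\sup\emptyset=0$, and take $t<\tau$. Let $\mathcal S$ be the finite set of pairs $(z,0)$ with $z$ a discontinuity point of $P_{\rm out}$. The entropy of $\int P_{\rm out}(\cdot|z+u)\pi(du)$ is continuous in $(z,\pi)$ at each point $(z,\mathcal N(0,v))$ with $(z,v)\notin\mathcal S$. By compactness, the difference
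$$H_{\mu,h}-\mathcal H(\omega_\mu+\zeta_\mu,\rho-q_{\mu,h})$$
is uniformly small when $\varrho_{\mu,h}$ is small and the argument of $\mathcal H$ avoids a fixed neighbourhood of $\mathcal S$.

Under (11), at times before $\tau$, this argument lies in $\mathcal S$ with measure zero. Indeed, either $q<\rho$ or $\zeta$ has positive variance. The same reasoning applies to $H_{\mu,\epsilon}$. Thus (8), (11) and (12) give
$$g(t,h)=\psi(h)+\int_0^tK_s(q^h_s)\,ds\qquad(t\le\tau,\ h\in\mathfrak h). \tag{13}$$

*Step 4: variation in $h$.* By (6) and (7), for almost every $t$ and all $h<h'$ in $\mathfrak h$,
$$\tfrac12(h'-h)\,q_t^h\le g(t,h')-g(t,h)\le\tfrac12(h'-h)\,q_t^{h'}.$$
So $g(t,\cdot)$ is convex, and $q_t^{h'}\to q(t,h)$ as $h'\downarrow h$ in $\mathfrak h$, for every $h\ge0$. In particular $a_t\le q(t,0)$. Increments of $g(t,\cdot)$ are limits of Riemann sums of the $q_t^{h}/2$, so they are non-decreasing in $t$. Convexity and this monotonicity extend to all $t$ by continuity.

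For $t>\tau$ we have $a_t=\rho$, so $g(t,h)=\rho h/2$ and $K_t=0$. Hence (13) holds for all $t$. Letting $h'\downarrow h$ in (13) gives (9). ∎

### 4.5 Interpolation path and fundamental sum rule

From now on we fix a realization of the limit. We follow a path along which labels are added while the side channel is weakened.

We first smooth the problem. Let $\tilde K_s$ be the Bernstein polynomial of degree $d$ of $K_s$ on $[0,\rho]$. It is convex and non-decreasing, and its first two derivatives are bounded by a constant $L_d$. By Lemma 1 and dominated convergence,
$$e_d=\int_0^\alpha\|K_s-\tilde K_s\|_\infty\,ds\to0\qquad(d\to\infty).$$
A superscript $\delta$ denotes averaging in $h$ against a smooth probability density on $[h,h+\delta]$.

Fix $t$, $h\ge0$ and $w>0$. Given a bounded measurable $r(s,u)\ge0$, define for $u\in[h,h+w]$
$$R(s,u)=u+\int_s^tr(v,u)\,dv,\qquad Q(s,u)=q^\delta\big(s,R(s,u)\big).$$
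Following [1], call the path *regular* if $u\mapsto R(s,u)$ is $\mathcal C^1$ with derivative at least $1$ for every $s$.

**Proposition 2 (Fundamental sum rule).** *For a regular path,*
$$g(t,h)=\frac1w\int_h^{h+w}\Big\{\psi\big(R(0,u)\big)+\int_0^t\Big(\tilde K_s(Q)-\frac{rQ}2\Big)ds\Big\}\,du+\mathcal R,$$
*where $|\mathcal R|\le e_d+\rho(w+\delta)+\alpha\rho L_d\,\delta/w$.*

*Proof.* Let $\kappa_s=(K_s\circ q(s,\cdot))^\delta$. By (9), $g^\delta(t,\cdot)=\psi^\delta+\int_0^t\kappa_s\,ds$, and $\kappa_s$ has bounded derivatives uniformly in $s$. The chain rule gives
$$g^\delta(t,u)=\psi^\delta\big(R(0,u)\big)+\int_0^t\Big(\kappa_s(R)-\frac{rQ}2\Big)ds.$$
Since $q(s,\cdot)$ is monotone,
$$|\kappa_s(R)-\tilde K_s(Q)|\le\|K_s-\tilde K_s\|_\infty+L_d\big(q(s,R+\delta)-q(s,R)\big).$$
By regularity, the integral over $u$ of the last difference is at most
$$\int_0^\infty\big(q(s,x+\delta)-q(s,x)\big)dx\le\rho\delta.$$
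It remains to use that $g(t,\cdot)$ and $\psi$ are $\rho/2$-Lipschitz. ∎

### 4.6 Lower and upper matching bounds

**Lower bound.** Fix $q\in[0,\rho]$ and choose $r(s,u)=2\tilde K_s'(q)$. This path is regular. Convexity gives $\tilde K_s(Q)-rQ/2\ge\tilde K_s(q)-rq/2$. By definition of $\psi^*$, we have $\psi(R(0,u))\ge R(0,u)q/2-\psi^*(q)$. So the expression in braces is at least $U_t(q)+hq/2-e_d$.

**Upper bound.** Choose the path adaptively, as the solution of
$$\partial_sR=-2\tilde K_s'\big(q^\delta(s,R)\big),\qquad R(t,u)=u.$$
The right side is bounded, measurable in $s$, and $\mathcal C^1$ in $R$ with bounded derivative. So the solution exists, is unique and is $\mathcal C^1$ in $u$. By Liouville's formula,
$$\partial_uR(s,u)=\exp\Big(\int_s^t2\tilde K_v''(Q)\,\partial_hq^\delta(v,R)\,dv\Big)\ge1,$$
so the path is regular.

Let $\bar q=2\psi'(R(0,u))\in[0,\rho]$. Then $\psi(R(0,u))=R(0,u)\bar q/2-\psi^*(\bar q)$. Since $r=2\tilde K_s'(Q)$, the point $Q$ minimizes $q\mapsto\tilde K_s(q)-rq/2$, and replacing $Q$ by $\bar q$ can only increase this function. So the expression in braces is at most $U_t(\bar q)+(h+w)\bar q/2+e_d$.

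**End of the proof of Theorem 1.** Sending $\delta\to0$, then $w\to0$, then $d\to\infty$ proves (3). At $h=0$ it gives $\max U_t=0$. The right derivative of (3) at $h=0$ shows that $q(t,0)$ is the largest maximizer $q_t$. By Proposition 1, $q_t$ is non-decreasing and $a_t\le q_t$ almost everywhere.

Finally, (9) at $h=0$ reads $\int_0^\alpha K_s(q_s)\,ds=0$. By the strict inequality in (5), $q_s\le a_s$ for almost every $s$ with $\nu_s(\mathbb R)>0$. ∎

## 5 Proofs of the limits of the errors

### 5.1 A comparison principle

For noisy halfspaces, with $u=\omega/\sqrt{v+\Delta}$,
$$\frac1{(v+\Delta)J(\omega,v)}=\frac{\eta(1-\eta)}{(1-2\eta)^2\,\mathsf N'(u)^2}+\frac1{j(u)},\qquad\frac1{j(u)}=\iint_{\mathbb R_+^2}\cosh\big(u(x-y)\big)e^{-\frac{x^2+y^2}2}dx\,dy.$$
So $j$ and $J(\cdot,v)$ are even, and decreasing on $\mathbb R_+$. The mean of such a function under $\mathcal N(\omega,\sigma^2)$ is largest at $\omega=0$, and there it decreases with $\sigma$. By (5) and Lemma 1, for $a\le a'<q<\rho$,
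$$\partial_qK(\omega,a;q)\le\partial_qK(0,a';q),\qquad\partial_qK(0,a';q)\ge c:=\tfrac12J(0,\rho)>0. \tag{14}$$

**Lemma 5.** *On $[0,\alpha]$, let $q$ be a learning curve for any $(\nu_t)$, and let $q^*$ be one for $\nu_t\equiv\delta_0$. Then $q_t\le q_t^*$ for all $t<\alpha$.*

*Proof.* By right-continuity, it suffices to show that $q_t\le q^*_{t+e}$ on $[0,\alpha-e]$ for each $e>0$. Suppose not. Let $t$ be the infimum of the times at which this fails, and let $b=q^*_{t+e}$. Then $b<\rho$. Write $K_s,U_s$ and $K_s^*,U_s^*$ for the kernels and potentials of the two curves.

Take $x>b$ with $\psi^*(x)<\infty$, and $t'\ge t$. We have $U_{t'}(b)\le0$ and $U^*_{t+e}(x)\le0=U^*_{t+e}(b)$. The terms in $\psi^*$ cancel, leaving
$$U_{t'}(x)\le\int_0^{t'}\big(K_s(x)-K_s(b)\big)ds-\int_0^{t+e}\big(K^*_s(x)-K^*_s(b)\big)ds.$$
We bound the integrands on three ranges.

- For $s<t$ we have $q_s\le q^*_{s+e}\le b$. By (14), the first integrand at $s$ is at most the second at $s+e$.
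- For $s\le e$, the second integrand is at least $c(x-b)$.
- For $s\in[t,t']$, convexity and $0\le K_s\le\ln2$ bound the first integrand by $(x-b)\ln2/(\rho-b)$.

Hence
$$U_{t'}(x)\le(x-b)\Big(\frac{(t'-t)\ln2}{\rho-b}-ce\Big),$$
which is negative for all such $x$ when $t'-t$ is small. Then $q_{t'}\le b\le q^*_{t'+e}$, contradicting the definition of $t$. ∎

### 5.2 Optimal errors: Proof of Theorem 2

**Uncertainty sampling.** This policy uses at most $mn$ pool vectors, so Lemma 2 provides an admissible $\epsilon\le2n^{-1/2}$. We first show that the perturbation barely moves the posterior mean. By the chain rule and data processing,
$$\sum_{\mu<m}I(Y_{\mu+1};Y'_\epsilon\,|\,\mathcal F_\mu)\le I(X;Y'_\epsilon)\le n\rho\epsilon/2.$$
With probability $n^{-1/4}$, the query is a fresh Gaussian vector $\phi$. Put $P_\phi(x)=P_{\rm out}(1|\phi\cdot x/\sqrt n)$. Pinsker's inequality gives
$$\frac1m\sum_{\mu<m}\mathbb E\big(\mathbb E[P_\phi(X)|\mathcal G_{\mu,\epsilon},\phi]-\mathbb E[P_\phi(X)|\mathcal F_\mu,\phi]\big)^2=O(n^{-1/4}).$$
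By Bessel's inequality for the coordinates of $\phi$, the same bound holds, in Euclidean norm, with $P_\phi(X)$ replaced by
$$\mathbb E_\phi[\phi\,P_\phi(X)]=\frac{(1-2\eta)\,X}{\sqrt{2\pi(|X|^2+n\Delta)}}.$$
This vector is within $o(1)$ in $L^2$ of a fixed positive multiple of $X/\sqrt n$. Therefore
$$\frac1m\sum_{\mu<m}\frac{\mathbb E|\hat x_{\mu,\epsilon}-\hat x_{\mu,0}|^2}n\to0. \tag{15}$$

Given $(D_\mu,X,B)$, the selected vector is centred with covariance at most $I$. The block size diverges, so $\mathbb E(\Phi_{\mu+1}\cdot\hat x_{\mu,0})^2/n\to0$ uniformly in $\mu$. With (15), this gives $\frac1m\sum_\mu\mathbb E\omega_\mu^2\to0$.

Thus $\nu_t=\delta_0$ in Theorem 1, and a learning curve for $\delta_0$ exists on every interval $[0,\alpha]$. By Lemma 5 it is unique on $[0,\alpha)$. These curves patch together into the unique curve $q^*$, and $a_t=q^*(t)$ almost everywhere.

By (15) and Lemma 2(ii), both $|\hat x_{\mu,0}|^2/n$ and $X\cdot\hat x_{\mu,0}/n$ are close to $q^*(\mu/n)$ on average over $\mu$. The classifier ${\rm sign}(\Phi_{\rm new}\cdot\hat x_{\mu,0})$ errs with probability equal to the angle between $\hat x_{\mu,0}$ and $X$, divided by $\pi$. (Where $q^*=0$, use a coin instead.) Both optimal errors are non-increasing in the number of labels. Averaging over $\mu/n\in[\alpha',\alpha]$ and letting $\alpha'\uparrow\alpha$ gives both upper bounds.

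**Converse.** Take any sequence of policies, and continue them arbitrarily up to a horizon $\alpha'>\alpha$. By Theorem 1 and Lemma 5, every limit point satisfies $a_t\le q^*(\alpha')$ almost everywhere.

For $\mu\ge\lfloor\alpha n\rfloor$, revealing $\mathcal G_{\mu,\epsilon}$ can only reduce the errors. The estimation error becomes $\rho-\mathbb Ea_\mu+o(1)$. By (8) for a fresh input, $\Phi_{\rm new}\cdot X/\sqrt n$ is conditionally close to $\mathcal N(\omega,\rho-a_\mu)$, where $\omega$ is asymptotically $\mathcal N(0,a_\mu)$. On average over $\mu$, the generalization error therefore becomes
$$\mathbb E\,\mathsf N\Big(-\frac{|\omega|}{\sqrt{\rho-a_\mu}}\Big)+o(1)=\frac1\pi\mathbb E\arccos\sqrt{a_\mu/\rho}+o(1). \tag{16}$$
Averaging over $\mu/n\in[\alpha,\alpha']$ and letting $\alpha'\downarrow\alpha$ gives both lower bounds. ∎

### 5.3 Query by committee: Proof of Theorem 3

Here $\psi^*(q)=-\frac12(q+\ln(1-q))$, so every learning curve starts at $0$ and stays below $1$. The posterior is a standard Gaussian restricted to a convex cone. The Brascamp–Lieb inequality [22] gives $C_{\mu,0}\preceq I$. Hence $\theta_{\mu,0}\le n^{-1/2}$ for every $\mu$, and $\epsilon=0$ is admissible.

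**Law of the margins.** Let $x,x'$ be distinct committee members and $\hat x=\hat x_{\mu,0}$. The variables $\hat x\cdot(x-\hat x)/n$ and $(x-\hat x)\cdot(x'-\hat x)/n$ have second moments at most $1/n$. Also $|x|^2/n\to1$, since $x$ has the law of $X$.

So, for a fresh input, the margin and the $2k$ fields of the committee are asymptotically distributed as $\omega=\sqrt{a_\mu}Z$ and $\omega+\sqrt{1-a_\mu}Z_l$, with independent standard Gaussians $Z_l$. Given $\omega$, a tie has probability $\binom{2k}kw_k(\omega/\sqrt{1-a_\mu})$.

While $a_\mu$ stays away from $1$, the block contains a tie with probability tending to one. The law of $\omega_\mu$ given the earlier steps is then close to $\nu^{k,a_\mu}$. Since $a_t\le q_t<1$, the martingale law of large numbers gives $\nu_t=\nu^{k,a_t}$ almost everywhere. By Theorem 1, $a_t=q_t$ almost everywhere.

**The equation.** For $a\le x<1$ let
$$\kappa(a,x)=\int\nu^{k,a}(d\omega)\,\mathbb E\,j\Big(\frac{\omega+\sqrt{x-a}\,Z}{\sqrt{1-x}}\Big).$$
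Both $j$ and $\nu^{k,a}$ are symmetric and unimodal, and this property is preserved by convolution. So increasing $\sqrt{x-a}$ and decreasing $\sqrt{1-x}$ each decrease $\kappa$. Hence $\kappa(a,\cdot)$ is non-increasing. For $x>q_{t-}$, (5) gives
$$2(1-x)\,U_t'(x)=\int_0^t\kappa(q_s,x)\,ds-x.$$
The right side is strictly decreasing in $x$. Its limit at $q_{t-}$ is at most $0$, because $q_{t-}$ maximizes $U_t$. So $U_t$ has no zero above $q_{t-}$, and $q$ is continuous.

Every $x\le q_t$ therefore equals $q_s$ for some $s\le t$, and then $U_t(x)=U_s(x)=0$. If $q_t>0$, the left derivative of $U_t$ at $q_t$ vanishes, which reads
$$\int_0^t\kappa(q_s,q_t)\,\mathbf 1(q_s<q_t)\,ds=q_t.$$
This is trivially true if $q_t=0$. The right derivative is at most $0$, so the same integral without the indicator is at most $q_t$. As $\kappa>0$, we conclude that $q$ is strictly increasing and solves (4).

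**Uniqueness.** Given a solution of (4), let $T$ be the image of Lebesgue measure under it. Then $\int_0^x\kappa(a,x)\,T(da)=x$ on its range. Let $S$ be the difference of two such measures on a common range $[0,b]$, with $b<1$. Writing $\kappa(a,x)=\kappa(a,a)+\int_a^x\partial_u\kappa(a,u)du$, we obtain
$$\kappa(x,x)\,S(dx)=-\Big(\int_0^x\partial_x\kappa(a,x)\,S(da)\Big)dx.$$
On $[0,b]$, $\kappa(x,x)$ is bounded below by a positive constant. The derivative $\partial_x\kappa$ is an average of $(j''(u)+uj'(u))/(2(1-x))$, so it is bounded. Gronwall's lemma for $|S|([0,x])$ gives $S=0$. The two solutions thus have the same inverse function, and coincide.

The derivation of the equation and this uniqueness argument apply verbatim with $\delta_0$ in place of $\nu^{k,a}$. This proves the statement about $q^*$.

**The errors.** We have shown that $a_{\lfloor tn\rfloor}\to q(t)$ in $L^1(dt)$, in probability, for every horizon. By (7) and the continuity of $q$, $a_m\to q(\alpha)$ in probability. Formula (16) holds at $\mu=m$ because $\theta_{m,0}\to0$. For a posterior sample $x$, the pair $(x,X)$ has the law of two committee members, so $x\cdot X/n\to q(\alpha)$. This gives both limiting errors. The exponent is computed next.

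### 5.4 Exponents and thresholds: End of the proof of Theorem 3 and proof of Corollary 1

Let $P_0=\mathcal N(0,1)$ and $\Delta=0$. For any learning curve, call $K_s(1)$ the information gain at time $s$. We claim that, for $t\ge2$,
$$0\le\int_0^tK_s(1)\,ds-\psi^*(q_t)\le\ln t+O(1). \tag{17}$$
The left inequality follows from $U_t(q_t)=0$.

For the right one, take $x=1-(1-q_t)/t^2$. The function $\mathcal H(\cdot,1)-h_2(\eta)$ is non-negative and integrable. Bounding the Gaussian density by its maximum, we get for $s\le t$ and a constant $c'$
$$K_s(1)-K_s(x)\le c'\sqrt{\frac{1-x}{x-q_s}}\le\frac{c'}{\sqrt{t^2-1}}.$$
Now use $U_t(x)\le0$ and $\psi^*(x)\le\psi^*(q_t)+\ln t$. This proves (17).

Both limiting errors lie within constant factors of $\sqrt{1-q_t}$, and hence of $e^{-\psi^*(q_t)}$. For $q^*$ the information gain is $c_\eta$, which proves Corollary 1(ii).

For the committee, the gain at overlap $a$ is $\int h_2(\mathsf N(\omega/\sqrt{1-a}))\,\nu^{k,a}(d\omega)$. It is positive and continuous in $a$, and it tends to $I_k$ as $a\to1$ by dominated convergence. So (17) first gives $q_t\to1$, and then $\psi^*(q_t)/t\to I_k$. This completes the proof of Theorem 3.

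For Corollary 1(i), note that $\psi^*(\rho)=\sup_rI(X_0;\sqrt rX_0+Z)=H(P_0)$. Let $\tau=\inf\{t:q^*(t)=\rho\}$. Since $K(0,a;\rho)=c_\eta$ for $a<\rho$,
$$U_t(\rho)=c_\eta\min(t,\tau)-H(P_0).$$
This is at most $0$ for all $t$, so $\tau$ is finite. By right-continuity $q^*(\tau)=\rho$. Hence $U_\tau(\rho)=0$, that is, $\tau=H(P_0)/c_\eta$. ∎
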